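\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=2cm]{geometry}
\newtheorem{lm}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem*{cor}{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}

\begin{document}

\begin{center}
{\Large\bf Bifurcation patterns of arbitrary complexity\\[3pt] in a finite-parameter unfolding of homoclinic tangencies}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract.}
We study $d$-parameter unfoldings of quadratic homoclinic tangencies in strongly dissipative systems. Under an explicit determinant condition, rescaled return maps converge to the full family of polynomials of degree $d+1$, for all values of the coefficients. For surface maps, seven parameters remove every restriction: each smooth one-dimensional map is a limit of rescaled return maps, with no perturbation of the family. In particular, there are polynomial automorphisms of the plane of degree eight whose rescaled iterates approximate all smooth one-dimensional maps.

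\section{Introduction}

The stability windows of dissipative chaotic models have shapes that recur from one model to another: bands, saddle and spring areas, and cross-road areas, or ``shrimps'' \cite{M87,Gal93}. Each shape is the bifurcation diagram of a family of one-dimensional polynomials. It recurs because return maps near homoclinic tangencies converge to that family after a rescaling. One quadratic tangency produces the parabola map, a cubic tangency produces cubic maps \cite{GST96}, and two quadratic tangencies produce a composition of two parabolas \cite{Be18,GLT}. The main theorem of Gonchenko, Li and Turaev \cite{GLT} adds a third parameter to a pair of tangencies and obtains
\begin{equation}\label{quartic}
\bar Y=M_2-(M_1-Y^2)^2+M_3Y .
\end{equation}
When the leading stable multiplier is real, each of their windows covers only one sign of $M_3$.

Which one-dimensional maps arise in this way in a given family? For a Baire generic system in the dissipative Newhouse domain, all of them do. This was shown for surfaces by Gonchenko, Shilnikov and Turaev \cite{GST07}. Mints and Turaev \cite{MT} proved it in every dimension, and also for Baire generic families. These proofs perturb the system, using more and more parameters as the accuracy grows, so they do not apply to a prescribed family. For the same reason, the conservative result of Garrido and Mart\'{\i}n \cite{GM} needs a sequence of models with an unbounded number of parameters.

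In this paper the family is prescribed. Theorem~\ref{th1} extends (\ref{quartic}) to any number of parameters and removes the restriction on $M_3$. Its proof combines known mechanisms: a modulus creates an extra tangency \cite{GST93}, and several tangencies merge into a degenerate one \cite{GST07,BFP,MT}.

The main result is Theorem~\ref{th2}: for surface maps, {\em seven parameters suffice to obtain every one-dimensional map}. Its proof builds on the work of Berger and Biebler \cite{BB} on wandering domains. From there we take a theorem on robust tangencies, and the scheme in which five tangencies are renewed in turn while the scale changes as $\beta\mapsto\beta^{3/2}$. We steer an interval slightly to the side of each fold, so that it is contracted almost affinely for as long as we wish. Two more parameters keep a cubic tangency in reserve until the interval is small enough to pass through it. Repeating this, we realize any composition of cubic polynomials, and such compositions are dense.

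\section{Problem setting and results}

\subsection{Control parameters and rescaling limits}

All families are $C^\infty$. Let $f_\ve$, $\ve\in\R^d$, be a family of diffeomorphisms of an $(n+1)$-dimensional manifold, or of flows on an $(n+2)$-dimensional one. For flows, the maps below act between cross-sections. Let $O$ be a saddle periodic point of $f_0$ with multipliers $\gamma,\lambda_1,\dots,\lambda_n$ such that
$$|\gamma|>1>\lambda:=|\lambda_1|\ge\dots\ge|\lambda_n|,\qquad \lambda|\gamma|<1 .$$
We assume that the multipliers of modulus $\lambda$ are either a single real one (a saddle) or a single pair $\lambda e^{\pm i\varphi}$ with $0<\varphi<\pi$ (a saddle-focus). A homoclinic orbit is {\em simple} if it is not in the strong stable manifold and, along it, the extended unstable manifold is transverse to the strong stable foliation. These are conditions (C1) and (C2) of \cite{GLT}. They hold automatically when $n=1$.

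By a {\em modulus} we mean one of the following functions of $\ve$:
\begin{itemize}
\item $\theta=-\ln\lambda/\ln|\gamma|$;
\item $\varphi$, if $O$ is a saddle-focus;
\item if $n=1$, $\theta_Q=-\ln\lambda/\ln|\gamma_Q|$, where $\gamma_Q$ is the unstable multiplier of a saddle $Q$ homoclinically related to $O$.
\end{itemize}
Our standing assumption is

\medskip\noindent{\bf (H)} {\em $O$ has $N\ge1$ simple quadratic homoclinic tangencies at $\ve=0$, with splitting parameters $\mu_1,\dots,\mu_N$, and there are $d-N\ge0$ moduli $\omega_j$ such that}
$$\det\frac{\partial(\mu_1,\dots,\mu_N,\omega_1,\dots,\omega_{d-N})}{\partial\ve}(0)\ne0 .$$
We call the $\mu_i$ and $\omega_j$ the control parameters. The main theorem of \cite{GLT} has $N=2$ and $d=3$.

A smooth family of maps $g_M:\R\to\R$ is a {\em rescaling limit} of $f_\ve$ if for all $r,L$ and $\eta>0$ there are
\begin{itemize}
\item an embedding $M\mapsto\ve(M)$ of the ball $|M|\le L$ into the ball $|\ve|<\eta$, and
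\item smooth local coordinates $(X,Y)\in\R^n\times\R$, depending smoothly on $M$,
\end{itemize}
in which some iterate of $f_{\ve(M)}$ is defined for $|X|,|Y|\le L$ and is $\eta$-close to
$$\bar X=0,\qquad \bar Y=g_M(Y)$$
in the $C^r$ norm with respect to $(X,Y,M)$. A single system is {\em universal} if its iterates approximate $(X,Y)\mapsto(0,h(Y))$ in the same sense, without parameters, for every smooth $h:\R\to\R$ (cf.\ \cite{GST07,MT}).

\subsection{Unfoldings with any number of parameters}

\begin{theorem}\label{th1}
Under condition {\rm(H)}, both families
\begin{equation}\label{poly}
\bar Y=M_1+M_2Y+\dots+M_dY^{d-1}\pm Y^{d+1},\qquad M\in\R^d,
\end{equation}
are rescaling limits of $f_\ve$.
\end{theorem}

The degree is the largest possible for a full polynomial family, since degree $d+2$ needs $d+1$ parameters. For $d=3$, family (\ref{poly}) with the minus sign is (\ref{quartic}) up to a change of parameters. So in the setting of \cite{GLT} one window contains both signs of $M_3$ and the value $M_3=0$. In exchange, our orbits may make more than two rounds. A single tangency is enough for (\ref{quartic}) if $O$ is a saddle-focus and $(\mu_1,\theta,\varphi)$ are independent. For $n=1$, a single tangency and $d-1$ moduli give degree $d+1$.

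\subsection{Seven-parameter unfoldings and the main theorem}

\begin{theorem}\label{th2}
Let $n=1$ and $d=7$, and let {\rm(H)} hold. Then:

{\rm(a)} for every smooth $h:\R\to\R$, the family $\bar Y=M_1+M_2h(Y)$ is a rescaling limit of $f_\ve$;

{\rm(b)} there is an open set of parameters, with $0$ in its closure, in which $f_\ve$ is universal for a residual set of $\ve$.
\end{theorem}

If $d>7$, the theorem applies to a seven-parameter subfamily. The saddle-node curve of the family in (a) is $M_2=1/h'(Y)$, $M_1=Y-h(Y)/h'(Y)$. It has a cusp at each non-degenerate inflection point of $h$ where $h'\ne0$. Thus one unfolding contains infinitely many different patterns.

\begin{cor}
For every sufficiently small $B\neq0$, the map
$$(X,Y)\mapsto\big(Y,\ Y^8+M_7Y^6+\dots+M_2Y+M_1+BX\big)$$
is universal for a residual subset of a non-empty open set of $M\in\R^7$.
\end{cor}

We do not know whether seven is the least number of parameters in Theorem~\ref{th2}, and we do not prove that theorem for $n>1$.

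\section{Normal forms of the local and global maps}

Throughout, $r$ is the required smoothness and $R\gg r$ is fixed. Coordinates of class $C^R$ suffice for a rescaling limit, because they can be approximated by $C^\infty$ ones at the end.

\subsection{Passage near the saddle}

Let $T_0$ be the local map near $O$. We write $e_k$ for any function that tends to zero exponentially as $k\to\infty$, together with all the derivatives we use, including those in the parameters.

By \cite{GST08} (see also \cite[Lemmas 1 and 2]{GLT}), there are $C^R$ coordinates $(x,y)$, where $x=(x',x'')$ consists of leading and non-leading components, with the following properties. We have $W^s_{loc}=\{y=0\}$ and $W^u_{loc}=\{x=0\}$. The strong stable leaves are $\{x'={\rm const},\,y=0\}$, and the extended unstable manifold is tangent to $\{{\rm d}x''=0\}$ along $W^u_{loc}$. Finally, $T_0^k(x_0,y_0)=(x_k,y_k)$ if and only if
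\begin{equation}\label{local}
x_k=\cX_k(x_0,y_k,\ve)=A^kx_0+\lambda^ke_k,\qquad y_0=\cY_k(x_0,y_k,\ve)=\gamma^{-k}(y_k+e_k).
\end{equation}
Here $A$ vanishes on $x''$ and acts on $x'$ as $\lambda_1$, or as $\lambda$ times the rotation by $\varphi$.

A homoclinic orbit has a global map $T=(F,G)$ from a neighborhood of a point $(0,y^-)$ to a neighborhood of a point $(x^+,0)$. It is a tangency of {\em degree} $\ell\geq2$ if $G(0,\cdot)$ has a zero of order $\ell$ at $y^-$. Continuing $y^-(\ve)$ as the zero of $\partial_y^{\ell-1}G(0,\cdot)$, we get
\begin{equation}\label{global}
G(0,y,\ve)=\sum_{j=0}^{\ell-2}\nu_j(\ve)(y-y^-)^j+D(\ve)(y-y^-)^\ell+O((y-y^-)^{\ell+1}),\qquad D\ne0 .
\end{equation}
The $\nu_j$ are the splitting parameters, and we write $\mu=\nu_0$ when $\ell=2$. One or several tangencies {\em unfold generically} if all their splitting parameters have independent differentials.

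The orbit is simple exactly when $Ax^+\ne0$ and $DT$ takes $\{{\rm d}x''=0\}$ to a plane transverse to $\{{\rm d}x'=0,\ {\rm d}y=0\}$. At a simple tangency, $b=F_y$ and $c=G_x$ therefore have non-zero leading components. Hence, if $Av\ne0$,
\begin{equation}\label{cos}
cA^kv=C\lambda^k\cos(k\varphi+\varphi_0),\qquad C\ne0,
\end{equation}
where $\varphi\in\{0,\pi\}$ and $\varphi_0=0$ for a saddle. In particular, $|cA^kv|\asymp\lambda^k$ for infinitely many $k$.

Simplicity is inherited. Indeed, (\ref{local}) shows that $DT_0^k$ takes a cone $|{\rm d}x''|\le C(|{\rm d}x'|+|{\rm d}y|)$ into the same cone with $C$ replaced by $e_k$. So a homoclinic orbit is simple whenever its global map is composed of global maps of simple orbits separated by high powers of $T_0$.

The following rescaling is that of \cite{GST96}.

\begin{lm}\label{resc}
Let a tangency of degree $\ell$ unfold generically in $\ell-1$ parameters, and let $k$ be even. In suitable coordinates and parameters, whose ranges grow without bound with $k$, the map $T_0^kT$ is
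$$\bar X=\lambda^{-k}A^kb\,Y+e_k,\qquad \bar Y=\sum_{j=0}^{\ell-2}M_{j+1}Y^j+({\rm sign}\,D)Y^\ell+e_k .$$
The corresponding parameter windows converge to the tangency.
\end{lm}

\begin{proof}
The map is given by $\bar x=\cX_k(F,\bar y)$ and $G=\cY_k(F,\bar y)$. By the implicit function theorem there is a point $(x^k,y^k)=(0,y^-)+e_k$ such that $x^k=\cX_k(F(x^k,y^k),y^k)$ and the $(\ell-1)$-th derivative of $G(x^k,y)-\cY_k(F(x^k,y),y^k)$ vanishes at $y=y^k$. The lower Taylor coefficients of this function are $\nu_j^k=\nu_j+e_k$. Put
$$|D|\gamma^k\beta^{\ell-1}=1,\quad x=x^k+\lambda^k\beta X,\quad y=y^k+\beta Y,\quad \nu_j^k=\gamma^{-k}\beta^{1-j}M_{j+1},$$
with $\beta>0$ and the scale factors evaluated at the tangency. Substitution in (\ref{local}) gives the formulas. The variable $X$ enters $\bar Y$ with the factor $(\lambda\gamma)^k$, which is exponentially small.
\end{proof}

Multiplying $X$ by a small constant makes $\bar X$ as small as we wish.

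\subsection{Passage near a basic set}

Now let $n=1$, and let $\Lambda_\ve$ be a basic set such that
\begin{equation}\label{diss}
\|Df^j|_{E^s}\|\le C\,\|Df^j|_{E^u}\|^{-300}\qquad\text{at each point of $\Lambda_\ve$, for all } j\ge0 .
\end{equation}
An {\em entry chart} is a small $\ve$-dependent chart $(x,y)$ in which $x=0$ is an arc of $f^KW^u_{loc}(p)$, for some $p\in\Lambda$. An {\em exit chart} is one in which $y=0$ is an arc of $f^{-K}W^s_{loc}(q)$, for some $q\in\Lambda$. Constants below depend on the charts only through $K$, their size, and bounds for the derivatives of the charts and their inverses.

\begin{lm}\label{conn}
Let $\ve$ range over a sufficiently small cube, depending only on $\Lambda$ and the family. For any exit chart $(x,y)$, any entry chart $(\bar x,\bar y)$ and any small enough $\sigma>0$, some iterate of $f_\ve$ has a branch
$$\bar x=\cX(x,\bar y,\ve),\qquad y=\cY(x,\bar y,\ve),$$
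defined for $(x,\bar y)$ in a neighborhood of zero independent of $\sigma$, such that
$$\|\cX\|_{C^R}\le\sigma^{20},\qquad\|\cY\|_{C^R}\le\sigma^{0.9},\qquad\sigma^{1.001}\le|\cY_{\bar y}|\le\sigma .$$
The derivatives of $\ln|\cY_{\bar y}|$ of orders $1,\dots,R$ are $O(1)$ if they involve $x$ or $\bar y$, and $O(|\ln\sigma|)$ otherwise.
\end{lm}

The proof is in Section~\ref{last}.

\subsection{Rescaling lemma}\label{steps}

Let $\Gamma$ be a tangency of degree $\ell\in\{2,3\}$ between $W^u(\Lambda)$ and $W^s(\Lambda)$ at $\ve=\ve^*$. Place an entry chart and an exit chart at the tangency point, and let $(F,G)$ be the change from the first to the second. We arrange that $F(0,0,\ve)=0$ and that (\ref{global}) holds with $y^-=0$. Put $D=D(\ve^*)$.

A {\em step} of size $\beta$ follows $(F,G)$ by a branch from Lemma~\ref{conn} to another entry chart. It has an output size $\bar\beta$. Write $s=\cY_{\bar y}(0,0,\ve^*)$. There are two kinds of steps.
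\begin{itemize}
\item {\em Quadratic} ($\ell=2$). We prescribe a small $\bar\beta\ge\beta^{3/2}$, take $\sigma=\beta^{1.99}/\bar\beta$, and put $\delta=s\bar\beta/(2D\beta)$. Then
$$\sigma\le\beta^{0.49},\qquad \beta^{0.993}\le|\delta|\le\beta^{0.98},\qquad |s|\bar\beta\ge\beta^2 .$$
\item {\em Cubic} ($\ell=3$). We prescribe $a_3\ne0$, take $\sigma=\beta^{1.49}$ and $\delta=0$, and put $\bar\beta=D\beta^3/(a_3s)$. We reverse $\bar y$ if necessary to make $\bar\beta>0$. Then $\beta^{1.52}\le\bar\beta\le\beta^{1.5}$.
\end{itemize}

Let $G^*=G-\cY(F,0,\ve)$. The {\em center} of the step is $z(\ve)=y^c(\ve)+\delta$, where $y^c$ is the zero of $\partial_y^{\ell-1}G^*(0,\cdot)$ near $0$. For a target function $\bar z(\ve)$ with $\|\bar z\|\le\bar\beta^{0.43}$, put
$$\cL[\bar z]=G(0,z)-\cY(F(0,z),\bar z),\qquad \cN=G^*_y(0,z).$$
These are functions of $\ve$, and $\|\cdot\|$ is the $C^{r+1}$ norm in $\ve$. Since $\|\cY\|_{C^R}\le\sigma^{0.9}$, we have
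\begin{equation}\label{close}
\|z\|\le\beta^{0.43},\qquad \|\cL[\bar z]-\nu_0\|\le\beta^{0.43},\qquad\|\cL[\bar z]-\cL[0]\|\le\bar\beta^{0.43}.
\end{equation}
For a cubic step we also have
\begin{equation}\label{close3}
\|\cL[\bar z]-\nu_0\|+\|\cN-\nu_1\|\le\beta^{1.3}.
\end{equation}

\begin{lm}\label{step}
Fix $L$, and let $\beta,\bar\beta$ be small enough. Put
$$x=\beta^4X,\quad y=z+\beta Y,\quad \bar x=\bar\beta^4\bar X,\quad \bar y=\bar z+\bar\beta\bar Y,\quad \ve=\ve^*+\beta^{0.4}E .$$
For $|X|,|Y|,|\bar Y|\le L$ and $|E|\le3$, the step is given by $\bar X=\rho_1$ and
$$\bar Y=\frac{\cL[\bar z]}{s\bar\beta}+Y+\rho_2\quad(\ell=2),\qquad
\bar Y=\frac{\cL[\bar z]}{s\bar\beta}+\frac{\beta\cN}{s\bar\beta}\,Y+a_3Y^3+\rho_2\quad(\ell=3).$$
The $C^r$ norms of $\rho_1,\rho_2$, as functions of $(X,Y,\bar Y,E)$, are at most $\beta^{0.005}+\bar\beta^{0.005}$.
\end{lm}

This lemma is also proved in Section~\ref{last}.

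\section{Proofs of Theorems 1 and 2}

\subsection{Proof of Theorem \ref{th1}}

We create transverse homoclinic orbits, exchange each modulus for a tangency, and merge all the tangencies. Each change of parameters is arbitrarily small, and all new orbits are simple by inheritance.

\begin{lm}\label{trans}
Let $\mu$ unfold a simple quadratic tangency. At some arbitrarily small $\mu$ there are a generically unfolding simple quadratic tangency and two simple transverse homoclinic orbits with opposite signs of $G_y$.
\end{lm}

\begin{proof}
Reversing $y$, we may assume $D>0$. For $\mu<0$ the curve $T(W^u_{loc})$ crosses $W^s_{loc}$ twice, with opposite signs. So it suffices to find a generically unfolding tangency at some $\mu<0$. Put $\mu=|\gamma|^{-k}u$.

Suppose that $\gamma^{-k}y^-<0$ for infinitely many $k$, and take $u$ near $-|y^-|$. With $y_k=y^-+|\gamma|^{-k/2}t$, the equation $G(\cX_k(x,y_k),y_k)=0$ becomes $u+Dt^2+e_k=0$. Solving for $t$, we find a piece $y=\gamma^{-k}(y^-+e_k)$ of $W^s(O)$. It has a generically unfolding quadratic tangency with $T(W^u_{loc})$ at $u=-|y^-|+e_k<0$.

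Otherwise $\gamma>0$ and $y^->0$. Take $u$ near $0$. The map $T_0^kT$ sends $(0,y^-+\gamma^{-k/2}t)$ to height $y_k$ when $u+Dt^2=y_k+e_k$. So $W^u(O)$ contains a graph $x=A^kx^++\lambda^ke_k$ over a neighborhood of $y^-$. The height of its image under $T$ has the non-degenerate minimum $\mu+cA^kx^++\lambda^ke_k$. Choose $k$ with $|cA^kx^+|\asymp\lambda^k$. If $cA^kx^+>0$, the minimum crosses zero with non-zero speed at some $\mu<0$. If $cA^kx^+<0$, this curve gives the two transverse orbits already at $\mu=0$, and we keep the original tangency.
\end{proof}

\begin{lm}\label{mod}
Suppose there are a simple transverse homoclinic orbit and a simple quadratic tangency. Let the parameters be the splitting parameter $\mu$ and a modulus $\omega$, shifted to vanish at the given system. Then two simple quadratic tangencies coexist and unfold generically at some arbitrarily small $(\mu,\omega)$.
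\end{lm}

\begin{proof}
First let $\omega$ come from $\theta$ or $\varphi$. Write $\theta'$ and $\varphi'$ for the $\omega$-derivatives at $0$, so that $(\theta',\varphi')\ne0$. Let the transverse orbit pass through $(0,y^\circ)$ and $(x^\circ,0)$. By (\ref{local}), $W^u(O)$ contains graphs $x=A^kx^\circ+\lambda^ke_k$, and $W^s(O)$ contains graphs $y=\gamma^{-m}(y^\circ+e_m)$. The index $\infty$ will stand for the local manifolds. The splitting parameter between the $T$-image of the $k$-th graph and the $m$-th graph is
$$\mu_{km}=\mu+cA^kx^\circ-\gamma^{-m}y^\circ+\lambda^ke_k+\gamma^{-m}e_m .$$

Take $k\to\infty$ with the cosine in (\ref{cos}) bounded away from zero, and take even $m$ with $m-k\theta(0)$ bounded. Put $\omega=t/k$ and $u=\gamma^m\mu$. Since $\lambda^k\gamma^m=|\gamma|^{m-k\theta}$, along a subsequence we have local $C^1$ convergence
$$\gamma^m(\mu_{\infty\infty},\ \mu_{k\infty},\ \mu_{\infty m},\ \mu_{km})\to(u,\ u+\Phi,\ u-y^\circ,\ u+\Phi-y^\circ),$$
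where $\Phi(t)=C|\gamma|^{-\theta't}\cos(\varphi't+\varphi_1)$ and $\Phi(0)\ne0$. Adding a fixed even number to $m$, we make $|\Phi(0)|>|y^\circ|$.

On the component of $\{\Phi\ne0\}$ containing $0$, the function $\ln|\Phi|$ is concave and unbounded below. Hence $|\Phi|=|y^\circ|$ has a simple root. If $\Phi=y^\circ$ there, the system $\mu_{\infty\infty}=\mu_{km}=0$ has a non-degenerate solution for large $k$. If $\Phi=-y^\circ$, the system $\mu_{k\infty}=\mu_{\infty m}=0$ has one.

For $\theta_Q$, first replace $W^s_{loc}(O)$ by a $C^R$-close piece of $W^s(Q)$, which exists by the inclination lemma. Pieces of $W^s(O)$ accumulate on this piece at the rate $\gamma_Q^{-m}$, by (\ref{local}) at $Q$. So the same argument applies with $\gamma_Q$ in place of $\gamma$. The resulting tangency with $m=\infty$ becomes homoclinic when $\infty$ is replaced by a much larger finite index.
\end{proof}

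\begin{lm}\label{raise}
Let simple tangencies of degrees $\ell$ and $2$ have splitting parameters $\nu=(\nu_0,\dots,\nu_{\ell-2})$ and $\mu$, and let $(\nu,\mu,\zeta)$ be coordinates in the parameter space. At $\zeta=0$ and some arbitrarily small $(\nu,\mu)$ there is a simple tangency of degree $\ell+1$, unfolded generically by $(\nu,\mu)$.

If $n=1$ and the hypotheses hold for all $\zeta$ in a compact cube, then the new tangency exists along a graph $(\nu,\mu)=\phi(\zeta)$ over this cube, with $\phi$ arbitrarily $C^1$-small.
\end{lm}

\begin{proof}
Let $T_1,T_2$ be the two global maps. We follow $(0,y)\in W^u_{loc}$ under $T_2T_0^kT_1$. Put $w=y_k-y_2^-$. By (\ref{local}),
$$w=\gamma^k(1+e_k)\,G^k(y),\qquad G^k(y)=G_1(0,y)-\cY_k(F_1(0,y),y_2^-).$$
The function $G^k$ has an expansion (\ref{global}) about a point $y^k$, with coefficients $\nu^k_j=\nu_j+e_k$. Put $\mu^k=G_2\big(\cX_k(F_1(0,y^k),y_2^-),y_2^-\big)=\mu+e_k$.

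Let $B=c_2A^kb_1$, and choose $k$ with $|B|\asymp\lambda^k$. Evaluating coefficients at $\nu=0$, $\mu=0$, define real $\alpha,\beta$ by
$$\alpha=D_1\gamma^k\beta^\ell,\qquad D_2\alpha^2=-B\beta .$$
Then $|\beta|^{2\ell-1}\asymp(\lambda\gamma^{-2})^k$ and $\alpha^2\asymp\lambda^k|\beta|$. Since $\lambda\gamma^{-2}>\lambda^3$, the numbers $\alpha$, $\beta$ and $\lambda^k/\alpha$ are exponentially small. Put
$$y=y^k+\beta Y,\qquad \nu_j^k=D_1\beta^{\ell-j}u_j,\qquad \mu^k=D_2\alpha^2u .$$
Then $w=\alpha(p(Y)+e_k)$, where $p=Y^\ell+\sum_{j\le\ell-2}u_jY^j$. The final height is
$$\mu^k+D_2w^2+B\beta Y+O(\lambda^k\alpha)+\alpha^2e_k=D_2\alpha^2(W+e_k),\qquad W=u+p(Y)^2-Y .$$

Let $p$ be the Taylor polynomial of degree $\ell$ of $\pm\sqrt{Y-u}$ at a point $Y_*>u$. The sign and $Y_*-u$ can be chosen to make $p$ monic, and then $Y_*$ to remove the term $Y^{\ell-1}$. With this choice $W$ has a zero of order exactly $\ell+1$ at $Y_*$.

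This solution of $W=W'=\dots=W^{(\ell)}=0$ is non-degenerate in the unknowns $(u,u_j,Y)$. Indeed, a kernel vector satisfies $\dot u+2p\dot p=O((Y-Y_*)^\ell)$ with $\deg\dot p\le\ell-2$. The $(\ell-1)$-th derivative of $1/p$ at $Y_*$ equals that of $\pm(Y-u)^{-1/2}$, so it is non-zero. Hence $\dot u=0$, then $\dot p=0$, and then $\dot Y=0$. The implicit function theorem gives the first assertion.

If $n=1$, then $|B|\asymp\lambda^k$ for all $k$, uniformly in $\zeta$. Differentiation in $\zeta$ costs only powers of $k$, which gives the second assertion.
\end{proof}

To prove the theorem, apply Lemma~\ref{trans} to $\mu_1$, and then Lemma~\ref{mod} to each modulus in turn. Each time keep the remaining control parameters fixed. The Jacobian of the new control parameters is then block triangular and non-degenerate. We arrive at $d$ simple quadratic tangencies that unfold generically.

Applying Lemma~\ref{raise} $d-1$ times in the same way gives a generically unfolding tangency of degree $d+1$, with a global map $T$. Let $T'$ be the global map of either transverse orbit from Lemma~\ref{trans}. For large even $m$, the surface $(T'T_0^m)^{-1}W^s_{loc}$ is close to $W^s_{loc}$. So $T'T_0^mT$ gives a generically unfolding tangency of the same degree at a nearby parameter, and the sign of $D$ is multiplied by that of $G'_y$. Both signs of $D$ therefore occur, and Lemma~\ref{resc} finishes the proof. \qed

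\subsection{Proof of Theorem \ref{th2} and of the corollary}

We use two more facts. The first is proved in Section~\ref{last}.

\begin{lm}\label{dense}
Compositions of polynomials $a_0+a_1Y+a_3Y^3$ with $a_3\ne0$ are dense in $C^\infty(\R)$, for the convergence of all derivatives on compact sets.
\end{lm}

The second is contained in Theorem 2.10 of Berger and Biebler \cite{BB}.

\medskip\noindent{\bf (BB)} {\em Let a $d$-parameter family of surface diffeomorphisms generically unfold $d$ quadratic homoclinic tangencies of an area-contracting saddle. Arbitrarily close to this parameter value there is an open set $V$ on which an iterate of $f_\ve$ has a continuously varying basic set $\Lambda_\ve$ with the following property. For every $\ve\in V$ there are $d$ quadratic tangencies between $W^u(\Lambda_\ve)$ and $W^s(\Lambda_\ve)$ that unfold generically.}

\medskip\noindent{\bf Step 1. Reduction to a H\'enon-like family.}
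Apply Lemma~\ref{resc} to the tangency of degree $8$ with $D>0$ constructed above. Approximate the coordinates and parameters by $C^\infty$ ones, and use $(X/b,\bar X/b)$ as new coordinates. On $[-4,4]^2$ the return map becomes
\begin{equation}\label{henon}
\bar X=Y,\qquad \bar Y=p(Y)+\psi(X,Y,p).
\end{equation}
Here $p$ is a monic polynomial of degree $8$ without the term $Y^7$, and its seven coefficients are the parameters. The function $\psi$ is as small as we like in $C^5$, and $\psi_X\ne0$. The maps in the corollary also have this form. We take $p$ near the Chebyshev polynomial $p_0$, defined by $p_0(2\cos t)=2\cos8t$.

Let $\chi:\R\to[-4,4]$ be smooth and equal to the identity on $[-3,3]$. Replace $\psi$ by
$$\psi(0,\chi(Y))+\int_0^X\psi_X(\chi(t),\chi(Y))\,dt .$$
Then (\ref{henon}) is a diffeomorphism of $\R^2$, unchanged on $[-3,3]^2$. Every bounded orbit lies in $[-2.5,2.5]^2$, as one sees by taking the supremum of $|Y|$ along it. All orbit segments used below stay close to bounded orbits, so the extension has no effect on the conclusions.

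For $\psi=0$, let $y_+$ be the fixed point of $p$ near $2$, and let $y_-$ be its preimage near $-2$. The unstable manifold of $(y_+,y_+)$ contains the graph of $p$ near each of the seven critical points $c_j$. The stable manifold contains the lines $Y=y_\pm$. At $p=p_0$ this gives seven quadratic tangencies, with splitting parameters $p(c_j)-y_\pm$.

They unfold generically. Suppose a variation $\dot p$ annihilates their differentials, and let $v$ be the affine function with $v(\pm2)=\dot y_\pm$. The polynomial $\dot p-v\circ p_0+vp_0'$ has degree at most $8$ and vanishes at all $c_j$ and at $\pm2$, so it is zero. Its coefficients of $Y^8$ and $Y^7$ give $v=0$, and hence $\dot p=0$.

The seven tangencies persist for small $\psi$, so (BB) applies. On $[-3,3]^2$ the derivative of (\ref{henon}) is bounded independently of $\psi$, while the Jacobian $-\psi_X$ is as small as we like. Thus $\Lambda$ satisfies (\ref{diss}). From now on $f_\ve$ denotes the iterate of (\ref{henon}) given by (BB). It suffices to approximate $M_1+M_2h(Y)$ with parameters in any given open subset of $V$.

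\medskip\noindent{\bf Step 2. Uniform tangencies.}
Consider the data consisting of $\ve$, an integer $K$, and seven generically unfolding quadratic tangencies between arcs of $f^KW^u_{loc}(p_j)$ and $f^{-K}W^s_{loc}(q_j)$. They form a locally compact space with a countable base. Local invariant manifolds and their parameter derivatives depend continuously on the base point. So each datum has a compact neighborhood on which the charts are uniformly bounded, $|D|$ is bounded below, and the seven differentials are almost constant. By Baire's theorem, one of these neighborhoods projects onto a set with an interior point in the given open set.

After an affine change of parameters we obtain a cube $|\ve|\le3a$, in the maximum norm, with the following property. At each of its points and for each $j=1,\dots,7$ there is a quadratic tangency {\em of type $j$}. Its charts are uniformly bounded, and its splitting parameter satisfies
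$$\|{\rm d}\mu-{\rm d}\ve_j\|\le1/20$$
on the whole cube. The same bounds hold for all sufficiently close pairs of arcs. Shrink the cube so that Lemma~\ref{conn} applies and (\ref{local}) holds at some periodic point $O_*\in\Lambda$.

Put $\zeta=(\ve_1,\dots,\ve_5)$. A {\em slice} is a graph $(\ve_6,\ve_7)=\phi(\zeta)$ with $\|D\phi\|\le1$. We need two observations.

(i) {\em Arbitrarily close to any point with $|\ve|\le a$ there passes a slice over $|\zeta|\le2a$, of slope at most $1/2$, along which there is a cubic tangency unfolded generically by $(\ve_6,\ve_7)$.} We call it a cubic slice. To find it, take tangencies of types $6$ and $7$ at the point. Approximate their arcs by arcs of the invariant manifolds of the orbit of $O_*$, which are dense. The common zero set of the two new splitting parameters is a graph of slope less than $1/10$ that passes close to the point. Now apply the second assertion of Lemma~\ref{raise}.

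(ii) {\em Let $\|{\rm d}H_j-{\rm d}\ve_j\|\le1/10$ for $j=1,\dots,5$. If all $|H_j|\le\eta$ at a point of a slice, then the $H_j$ have a common zero on the slice within distance $2\eta$,} provided that everything is defined on this ball. This holds because $\|D_\zeta H-I\|\le1/10$ on the slice.

\medskip\noindent{\bf Step 3. The chain of steps.}
By Lemma~\ref{dense} it suffices to approximate $P_{J+1}\circ P_J\circ\dots\circ P_1$. Here $P_1,\dots,P_J$ are given polynomials $a_0+a_1Y+a_3Y^3$, and $P_{J+1}=M_1+M_2Y+a_3Y^3$ with a small fixed $a_3\ne0$. Enlarge the range of the phase variables in Lemma~\ref{step} to contain a neighborhood of the values of all partial compositions. Fix a small $\beta_0$.

At the start of stage $i$ we have a parameter $\ve^i$, a size $\beta_i$, and a tangency $\Gamma_i$ present at $\ve^i$. We also have a slice $\Sigma$ through $\ve^i$ and five functions $H_j$ that vanish at $\ve^i$, with indices read modulo $5$. Initially $\ve^0=0$, $\Sigma=\{\ve_6=\ve_7=0\}$, the $H_j$ are splitting parameters of tangencies of type $j$, and $\Gamma_0$ is the one of type $5$. Stage $i$ consists of four operations.

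\begin{enumerate}
\item Choose at $\ve^i$ a tangency of type $i+1$ (mod $5$), and replace $H_{i+1}$ by its splitting parameter. Let $\Gamma_{i+1}$ be this tangency, unless step $i+1$ is declared cubic. In that case $\Gamma_{i+1}$ is the cubic tangency carried by $\Sigma$.

\item Build step $i$, of size $\beta_i$, from $\Gamma_i$ to the entry chart of $\Gamma_{i+1}$, with $\ve^*=\ve^i$. Its output size is $\beta_{i+1}$. For a quadratic step take $\beta_{i+1}=\beta_i^{3/2}$. This defines $s_i$, $z_i$, $\cL_i$ and $\cN_i$.

\item Update the equations.
\begin{itemize}
\item If step $i$ is quadratic, replace $H_i$ by $\cL_i[0]$.
\item If step $i-1$ is quadratic, replace $H_{i-1}$ by $\cL_{i-1}[z_i]$.
\item If step $i-1$ is cubic, with the polynomial $a_0+a_1Y+a_3Y^3$, replace $\Sigma$ by
\begin{equation}\label{slice}
\cL_{i-1}[z_i]=a_0s_{i-1}\beta_i,\qquad \beta_{i-1}\cN_{i-1}=a_1s_{i-1}\beta_i .
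\end{equation}
\item If $i=0$, or if step $i-5$ was cubic, replace $\Sigma$ by a cubic slice passing within $\beta_i$ of $\ve^i$.
\end{itemize}

\item Let $\ve^{i+1}$ be the nearby zero of $H_1,\dots,H_5$ on $\Sigma$.
\end{enumerate}

Once a cubic slice is installed, its charts have bounds that are uniform along the slice and stay fixed while $\beta_i\to0$. We declare step $m$ cubic, with the next polynomial on our list, only when the slice has been in place for at least two stages and $\beta_{m-2}$ is small relative to these bounds. The charts of the cubic tangency are needed only on a cube of fixed size, which then contains all later parameters. Thus (\ref{close}), (\ref{close3}) and Lemma~\ref{step} hold at every step. For steps that involve no cubic tangency this follows from Step 2 and the smallness of $\beta_0$.

We check that operation 4 is possible. By (\ref{close}), each $H_j$ is $C^1$-close to a splitting parameter of type $j$, and the updates change its value at $\ve^i$ by at most $\beta_i^{0.43}$. The cubic slice is the non-degenerate zero set of $(\nu_0,\nu_1)$. By (\ref{close3}) and $|s_{i-1}|\beta_i\asymp\beta_{i-1}^3$, equations (\ref{slice}) define locally a slice at $C^1$ distance $O(\beta_{i-1}^{1.3})$ from it. This distance is less than $\beta_i^{0.43}$. So (ii) gives $\ve^{i+1}$ with $|\ve^{i+1}-\ve^i|\le\beta_i^{0.4}$. Since $\beta_{i+1}\le\beta_i^{3/2}$,
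\begin{equation}\label{drift}
|\ve^j-\ve^i|\le2\beta_i^{0.4}\qquad\text{for all } j>i .
\end{equation}
In particular, all parameters remain in $|\ve|\le a$.

\medskip\noindent{\bf Step 4. Closing the chain.}
Let $m$ be the cubic step assigned to $P_{J+1}$. Make the quadratic step $m+1$ go to the entry chart of $\Gamma_0$, with $\bar\beta=\beta_0$ and $\bar z=z_0$. At this last stage put $H_{m+1}=\cL_{m+1}[z_0]$, and use $(a_0,a_1)=(M_1,M_2)$ in (\ref{slice}). Denote the resulting parameter $\ve^{m+2}$ by $\ve(M)$. It satisfies (\ref{drift}).

The map $M\mapsto\ve(M)$ is an embedding, since (\ref{slice}) recovers $M$ from $\ve$. The seven equations have bounded derivatives and a Jacobian with bounded inverse, and $M$ enters them linearly with coefficients $O(\beta_m^2)$. So the derivatives of $\ve(M)$ of orders $1,\dots,r$ are $O(\beta_m^2)$.

We now apply Lemma~\ref{step} to every step at $\ve=\ve(M)$. For $i\ge m-2$ the equations of step $i$ hold exactly. For earlier steps they have been dropped, and we must check that they still hold accurately enough.

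If step $i\le m-3$ is quadratic, then $\cL_i[z_{i+1}]$ vanishes at $\ve^{i+4}$, because $H_i$ is replaced only at stage $i+4$. By (\ref{drift}),
$$|\cL_i[z_{i+1}](\ve(M))|\le C\beta_i^{0.4\cdot(3/2)^4}=C\beta_i^{2.025},\qquad\text{while}\quad|s_i|\beta_{i+1}\ge\beta_i^2 .$$
If step $i<m$ is cubic, its equations (\ref{slice}) hold at $\ve^{i+5}$, and
$$|\ve(M)-\ve^{i+5}|\le2\beta_i^{0.4\cdot(3/2)^5}=2\beta_i^{3.0375},\qquad\text{while}\quad|s_i|\beta_{i+1}\asymp\beta_i^3 .$$
In both cases the rescaled coefficients differ from the intended ones by at most $\beta_i^{0.02}$. The same bound holds for their $M$-derivatives, since those of $\ve(M)$ are at most $\beta_i^4$. The rescaled parameter $E$ of each step has bounded $M$-derivatives.

We can therefore solve for $\bar Y$ in Lemma~\ref{step}. Each quadratic step is the projection $\pi(X,Y)=(0,Y)$, and each cubic step is $(0,P_j(Y))$, up to a $C^r$ error in $(X,Y,M)$. The sum of all these errors is $O(\beta_0^{0.005})$.

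The number of quadratic steps is not bounded, but their errors only add up. Indeed, for a composition $\Psi_k=\psi_k\circ\dots\circ\psi_1$ we have
$$\Psi_k-\pi=\pi(\Psi_{k-1}-\pi)+(\psi_k-\pi)\circ\Psi_{k-1}.$$
By induction, $\|\Psi_k-\pi\|_{C^r}\le C\sum_j\|\psi_j-\pi\|_{C^r}$ as long as the sum is small.

The number of cubic steps is $J+1$, which is fixed. The chain starts and ends in the same coordinates $x=\beta_0^4X$, $y=z_0+\beta_0Y$. So the return map tends to $(0,P_{J+1}\circ\dots\circ P_1(Y))$ as $\beta_0\to0$. This proves (a).

For (b), take $M=(0,1)$. For given $h,r,L,\eta$, the set of $\ve\in V$ at which some rescaled iterate is $\eta$-close to $(0,h(Y))$ is open, and we have shown that it is dense in $V$. Intersect these sets over polynomials $h$ with rational coefficients and integers $r,L,1/\eta$. This gives a residual subset of $V$ consisting of universal systems, which proves the corollary. In the original parameters $V$ lies in a window of Lemma~\ref{resc}, and such windows come arbitrarily close to $0$. Their union gives (b). \qed

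\section{Proofs of Lemmas \ref{conn}, \ref{step} and \ref{dense}}\label{last}

\begin{proof}[Proof of Lemma \ref{conn}]
We use Shilnikov's boundary value problem \cite{Sh67}; see \cite{Be18} for similar estimates. At each point of $\Lambda$ take small coordinates whose axes are the local stable and unstable manifolds. They can be chosen uniformly bounded in every $C^k$ norm, jointly with $\ve$. Using an adapted metric, we write the map along an orbit of $\Lambda$ as
$$x_{j+1}=x_j\,a_j(x_j,y_j,\ve),\qquad y_{j+1}=y_j\,g_j(x_j,y_j,\ve),\qquad |a_j|,\ |g_j|^{-1}\le\kappa<1 .$$

Given $x_0$ and $y_I$, the equations $x_{j+1}=x_ja_j$, $y_j=y_{j+1}/g_j$ define a contraction in the maximum norm, uniformly in $I$. So all $x_j,y_j$ have uniformly bounded derivatives in $(x_0,y_I,\ve)$. Moreover,
\begin{equation}\label{prod}
x_j=x_0\prod_{i<j}a_i,\qquad y_j=y_I\prod_{j\le i<I}g_i^{-1}.
\end{equation}
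Hence derivatives of order $k$ of $x_j$ are $O((1+j)^k\kappa^j)$, and those of $y_j$ are $O((1+I-j)^k\kappa^{I-j})$. These bounds are summable in $j$. Therefore a derivative of $S=\sum\ln|g_i|$ is $O(1)$ if it involves $x_0$ or $y_I$, and $O(I)$ otherwise. Since
$$|\partial y_0/\partial y_I|=e^{-S}\,|1-y_IS_{y_I}|,$$
the same bounds hold for $\ln|\partial y_0/\partial y_I|$ in small enough coordinates. The products in (\ref{prod}) are comparable to the contraction and expansion along the reference orbit.

Take the parameter cube so small that the points of $\Lambda$ move little and each $\ln|g_j(0,0,\ve)|$ changes by a relative amount less than $10^{-4}$. Let $q$ and $p$ be the base points of the exit and entry charts. By transitivity and local product structure, there is an orbit segment in $\Lambda$ with three parts:
\begin{itemize}
\item it follows the forward orbit of $q$ until the expansion is of order $\sigma^{-0.9205}$;
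\item it makes a transition of bounded length;
\item it follows a segment of the past of $p$ that ends at $p$ and has expansion of order $\sigma^{-0.08}$.
\end{itemize}
Its length is $I=O(|\ln\sigma|)$. Over the whole cube its expansion lies between $\sigma^{-1.0003}$ and $\sigma^{-1.0007}$.

Apply (\ref{prod}) along the orbits of $q$ and $p$, and use (\ref{diss}). The local stable manifold at the start of the segment is within $\sigma^{0.92}$ of $W^s_{loc}(q)$. The local unstable manifold at its end is within $\sigma^{23}$ of $W^u_{loc}(p)$. All higher derivatives are bounded, so interpolation gives the bounds $\sigma^{0.91}$ and $\sigma^{22}$ in $C^R$, including the parameters. Also, (\ref{prod}) gives $\|y_0\|_{C^R}\le\sigma^{0.99}$ and $\|x_I\|_{C^R}\le\sigma^{22}$.

It remains to pass to the given charts, by uniformly smooth changes of coordinates. The implicit function theorem gives $\cX$ and $\cY$ with the stated norms. By the chain rule, $\cY_{\bar y}$ is $\partial y_0/\partial y_I$, evaluated at uniformly smooth functions of $(x,\bar y,\ve)$, times a uniformly smooth factor bounded away from zero. The remaining estimates follow.
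\end{proof}

\begin{proof}[Proof of Lemma \ref{step}]
Every $O(\cdot)$ below also bounds the derivatives in $(X,Y,\bar Y,E)$. We have $\bar\beta\ge\beta^{1.52}$ and $\sigma\le\beta^{0.49}$, so $\bar X=\cX/\bar\beta^4=O(\beta^3)$.

Put $Z(x,\bar y)=\cY(x,\bar y)-\cY(x,0)$, $F=F(x,y)$ and $F_0=F(0,z)$. The equation $G=\cY(F,\bar y)$ can be written as
$$\cL[\bar z]+\big[G^*(x,y)-G^*(0,z)\big]=\big[Z(F,\bar z)-Z(F_0,\bar z)\big]+\big[Z(F,\bar y)-Z(F,\bar z)\big].$$

In our domain $\partial_y^\ell G^*=\ell!\,D+O(\beta^{0.4})$. By the choice of $z$, the first bracket equals
$$2D\delta\beta Y+O(\beta^2+|\delta|\beta^{1.4})\quad(\ell=2),\qquad \cN\beta Y+D\beta^3Y^3+O(\beta^{3.4})\quad(\ell=3).$$

Lemma~\ref{conn} gives $Z_x(\cdot,\bar z)=O(|s|\bar\beta^{0.43})$, and $F-F_0=O(\beta)$. So the second bracket is $|s|\bar\beta\,O(\beta\bar\beta^{-0.57})=|s|\bar\beta\,O(\beta^{0.1})$.

The same lemma gives $\cY_{\bar y}=s\,(1+O(\beta^{0.39}+\bar\beta^{0.4}))$. So the third bracket is $s\bar\beta\,(\bar Y+O(\beta^{0.39}+\bar\beta^{0.4}))$.

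Divide by $s\bar\beta$, which equals $2D\delta\beta$ for $\ell=2$ and $D\beta^3/a_3$ for $\ell=3$. Since $\beta/|\delta|\le\beta^{0.007}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{dense}]
The closure $\mathcal S$ of these compositions is a semigroup. It contains the affine maps, and hence all polynomials of degree at most three.

Consider the polynomial vector fields whose time-$t$ maps are limits of elements of $\mathcal S$ on every compact interval where they are defined. By Euler's method they include all fields of degree at most three. By the product formulas for sums and commutators of flows, they form a Lie algebra. Since $[Y^2\partial_Y,Y^j\partial_Y]=(j-2)Y^{j+1}\partial_Y$, this algebra contains all polynomial fields.

An increasing diffeomorphism $\psi$ of $\R$ is the time-one map of the non-autonomous field that generates $(1-t)Y+t\psi(Y)$. On compact sets this field is approximated by fields polynomial in $Y$ and piecewise constant in $t$. So $\psi\in\mathcal S$.

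It remains to treat a Morse function $h$ that has distinct critical values and equals $Y$ for large $|Y|$, since such functions are dense. We use induction on the number of critical points. Choose consecutive critical points $u<v$ with the least value of $|h(u)-h(v)|$. On each of the two adjacent intervals of monotonicity the variation of $h$ is strictly larger. So there is an interval $U\supset[u,v]$, with no other critical points, such that $h([u,v])$ lies strictly between the values of $h$ at the ends of $U$.

Let $\tilde h$ agree with $h$ outside $U$ and near its ends, and have no critical points in $U$. Then $h=\tilde h\circ w$, where $w=(\tilde h|_U)^{-1}\circ h$ on $U$ and $w$ is the identity elsewhere. The map $w$ has exactly two critical points, both non-degenerate. Let $P$ be a cubic polynomial with a positive leading coefficient and the same critical values. Then $w=P\circ\psi$ for an increasing diffeomorphism $\psi$, defined on each interval of monotonicity and smooth at $u,v$ by the Morse lemma. Thus $w\in\mathcal S$. By induction $\tilde h\in\mathcal S$, and so $h\in\mathcal S$.
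\end{proof}

\end{document}
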